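\documentclass{amsart}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Lip}{\operatorname{Li}^{(p)}}
\newcommand{\fli}{\operatorname{li}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\begin{document}
\title[Finite polylogarithms and factorials]{Finite polylogarithms and factorials below the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:intro}

The finite polylogarithms $\fli_n(z)=\sum_{k=1}^{p-1}z^k/k^n$ were studied by Kontsevich and by Elbaz-Vincent and Gangl~\cite{EG}. Besser~\cite{Bes} obtained them by reduction from Coleman's $p$-adic polylogarithms $\Li_n$~\cite{Col}. His argument rests on the values of $\Li_n$ at roots of unity. These are the constants of integration of Coleman's theory, and he found that their leading digits are sums of $p-1$ terms. Numerical work with $p$-adic regulators requires such constants~\cite{BdJ}, and one would like to know how their cost grows with $p$. At $z=1$ the sums, cut off at any $N<p$, are up to sign the Taylor coefficients of the logarithmic derivative of $(1+X)\cdots(N+X)$. The question is therefore tied to an older one, that of computing $N!$ modulo $p$.

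Strassen~\cite{Str} showed in 1976 that about $p^{1/2}$ operations suffice. His method was extended to linear recurrences by Chudnovsky and Chudnovsky~\cite{CC}, and improved by a logarithmic factor by Bostan, Gaudry and Schost~\cite{BGS}. Searches for Wilson primes have gained constant factors from identities between factorials, and much more by treating all primes up to a bound together~\cite{CDP,CGH}. Tal~\cite{Tal} has given a quantum algorithm which saves a power of $p$ if $p-1$ has a divisor of suitable size. For a single prime and a classical computer, we know of no published general method which saves more than a power of $\log p$. Here we pass this barrier for every prime, and we lower the exponent $1/2$ for most primes.

It is convenient to state the result for Morita's function $\Gamma_p\colon\Z_p\to\Z_p^\times$, with $p$ odd. This is the continuous extension of $m\mapsto(-1)^m\prod_{0<k<m,\,p\nmid k}k$. Its value modulo $p^r$ depends only on the argument modulo $p^r$. Time is measured in bit operations, and densities are taken in the set of primes. A Las Vegas algorithm uses random bits but never gives a wrong answer.

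\begin{theorem}\label{main}
Fix $r\ge1$, and consider the problem of computing $\Gamma_p(x)$ modulo $p^r$, given $p$ and $x\in\Z/p^r$.
\begin{enumerate}
\item[(a)] There is a deterministic algorithm which solves it, for every $p$ and $x$, in time at most
\begin{equation*}
p^{1/2}\exp\left(-\Big(\frac{\log 2}{8}+o(1)\Big)\frac{\log p}{\log\log p}\right)\;.
\end{equation*}
\item[(b)] For every $\delta>0$ there is a Las Vegas algorithm which solves it in expected time $O(p^{1/2-\delta})$, for every $x$ and for every $p$ outside a set of upper density at most $C_0\exp(-\delta^{-1/3})$. Here $C_0$ is an absolute constant.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{polylog}
Fix $n,d,r\ge1$ and let $\alpha$ be a primitive $d$-th root of unity. The bounds of the theorem hold for the computation modulo $p^r$ of
\begin{equation*}
N!\quad\text{and}\quad\sum_{k=1}^N\frac{\alpha^k}{k^n}\qquad(0\le N<p)\;,
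\end{equation*}
and, if $d>1$, of $\Li_n(\alpha)$. In particular they hold for the Wilson quotient modulo $p$.
\end{corollary}

We do not obtain a power saving for every prime. We also do not treat polylogarithms at a general argument, except in weight one, where Remark~\ref{weightone} gives the exponent $1/3$.

Part (a) combines Strassen's method with the distribution relation. That relation has long been used to shorten congruences for Bernoulli numbers~\cite{TW,BHMT}. We apply it to all the divisors of a highly composite number at once. Part (b) starts from exactly known Gauss sums, an idea present for divisors of $p-1$ in \cite{CDP,CGH,Tal}. We recover these sums by the lattice algorithm of Gentry and Szydlo~\cite{GS}, in the form proved by Lenstra and Silverberg~\cite{LS}. We take the sums over extensions of $\F_p$, so that no condition on $p-1$ is needed.

\section{The proof}
\label{sec:proof}

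We may assume that $p$ is large, and in particular that $p>2r$. The notation $\Ot$ hides powers of $\log p$ and constants depending on the fixed parameters. We work in the ring $R=\Z[X]/(p,X)^r$, where a ring operation or the inversion of a unit takes time $\Ot(1)$. For an interval of integers $I\subset[1,p-1]$ put
\begin{equation*}
P(I;X)=\prod_{k\in I}(k+X)\in R^\times\;,\qquad F_N(X)=P([1,N];X)\;.
\end{equation*}
These products carry the same information as $\Gamma_p$.

\begin{lemma}\label{equiv}
Let $0\le N<p$ and $y\in\Z_p$. Then
\begin{equation}\label{shift}
\Gamma_p(1+N+py)\equiv(-1)^NF_N(py)\,\Gamma_p(1+py)\pmod{p^r}\;.
\end{equation}
Modulo $p^r$ this function of $y$ has the form $\sum_{e<r}p^eA_e(y)$, with $A_e\in\Z_p[y]$ of degree at most $2e$. Its values can be computed from $F_N$ and $F_{p-1}$ in time $\Ot(1)$. Conversely, $F_N$ can be computed in time $\Ot(1)$ from $2r$ values of $\Gamma_p$ modulo $p^r$.
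\end{lemma}
\begin{proof}
By continuity we may take $y$ to be a positive integer. The definition of $\Gamma_p$ gives \eqref{shift}, and also
\begin{equation*}
\Gamma_p(1+py)\equiv-\prod_{u=0}^{y-1}\big(-F_{p-1}(pu)\big)\pmod{p^r}\;.
\end{equation*}
By Wilson's theorem each factor is $1$ modulo $p$. Since $p>2r$, the series for $\log$ and $\exp$ may be cut off before degree $r$. Hence $\log(-F_{p-1}(pu))\equiv\sum_{1\le e<r}p^eB_e(u)$, with $B_e\in\Z_p[u]$ of degree at most $e$. Summation over $u<y$ turns $B_e$ into a polynomial in $y$ over $\Z_p$ of degree at most $e+1\le2e$. Taking the exponential gives the asserted form, and the first algorithm.

Conversely, \eqref{shift} gives $F_N(py)$ modulo $p^r$ for $y=0,\dots,r-1$. Interpolation then gives the coefficient of $X^j$ in $F_N$ modulo $p^{r-j}$.
\end{proof}

We need Strassen's method for many intervals at once. What matters is that the cost depends on the size of their union, however much they overlap.

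\begin{proposition}\label{many}
Let $J_1,\dots,J_T\subset[1,p-1]$ be intervals, given by their endpoints, whose union has $L$ elements. Then all the $P(J_t;X)$ can be computed in time $\Ot(L^{1/2}+T)$.
\end{proposition}
\begin{proof}
Over a commutative ring, a product of $D$ monic linear polynomials can be expanded and evaluated at $M$ points in $D+M$ operations, up to logarithmic factors \cite[Chapter 10]{GG}. Call $(uh,(u+1)h]$, with $u\in\Z$, a block of length $h$. The product of $k+X$ over this block is the value at $Y=uh$ of $\prod_{i=1}^h(Y+i+X)\in R[Y]$. So the products over any $M$ blocks of length $h$ cost $\Ot(h+M)$.

Let $b$ be a power of $2$ with $L^{1/2}\le b<2L^{1/2}$. Each $J_t$ is the disjoint union of a run of consecutive blocks of length $b$ and of at most two blocks of each length $2^i<b$. The short blocks cost $\Ot(b+T)$ in all.

The runs together involve at most $L/b$ distinct blocks, which we list in increasing order by sorting the endpoints of the runs. We compute the product over each listed block, and then the partial products along the list. The product over a run is the quotient of two of these partial products. This also costs $\Ot(b+T)$.
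\end{proof}

The distribution relation lets us replace an interval by other intervals of the same total length.

\begin{lemma}\label{distribution}
Let $I\subset[1,p-1]$ be an interval and let $d\ge1$ be prime to $p$. For $0\le j<d$ put $I_j=\{y\in\Z: dy-jp\in I\}$. Then the $I_j$ are intervals in $[1,p-1]$, and
\begin{equation*}
\prod_{\substack{k\in I\\ k\equiv-jp\ (d)}}(k+X)=d^{|I_j|}\,P\Big(I_j;\frac{X-jp}{d}\Big)\;.
\end{equation*}
The product of these $d$ expressions is $P(I;X)$.
\end{lemma}
\begin{proof}
For each $k\in I$ there is exactly one $j$ such that $y=(k+jp)/d$ is an integer. We then have $0<y<p$ and $k+X=d\,(y+(X-jp)/d)$. The substitution $X\mapsto(X-jp)/d$ preserves the ideal $(p,X)$, so it is defined on $R$.
\end{proof}

We shall cut $[1,N]$ into pieces and choose $d$ separately for each piece, in such a way that the new intervals fall into one small set. The following lemma provides the pieces. We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer.

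\begin{lemma}\label{cover}
Let $Q$ be the product of the first $w$ primes, let $\tau=2^w$, and let $0<\varepsilon\le1/4$. The set of $\theta\in[0,1]$ such that $\|m\theta\|>\varepsilon$ for every divisor $m$ of $Q$ has measure at most $e^{2\sqrt w}/(2\varepsilon\tau)$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the characteristic function of $\{\|\theta\|\le\varepsilon\}$ minus its mean $2\varepsilon$, and let $\hat\varphi(k)$ be its Fourier coefficients. For $n\ge1$, the number of $j$ modulo $n$ with $\|\theta+j/n\|\le\varepsilon$ is $\lfloor2\varepsilon n\rfloor$ or $\lfloor2\varepsilon n\rfloor+1$. Its mean over $\theta$ is $2\varepsilon n$, so its variance is at most the fractional part of $2\varepsilon n$. By Parseval's formula,
\begin{equation*}
\sum_{k\in\Z}|\hat\varphi(kn)|^2=\int_0^1\Big(\frac1n\sum_{j=0}^{n-1}\varphi(\theta+j/n)\Big)^2d\theta\le\frac{2\varepsilon}{n}\;.
\end{equation*}
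If $m/n=m'/n'$ in lowest terms, the Cauchy--Schwarz inequality now gives
\begin{equation*}
\int_0^1\varphi(m\theta)\varphi(n\theta)\,d\theta=\sum_{k\in\Z}\hat\varphi(kn')\hat\varphi(-km')\le\frac{2\varepsilon}{\sqrt{m'n'}}\;.
\end{equation*}
Put $S(\theta)=\sum_{m\mid Q}\varphi(m\theta)$. Summing over pairs of divisors, we get
\begin{equation*}
\int_0^1S(\theta)^2\,d\theta\le2\varepsilon\prod_{q\mid Q\text{ prime}}(2+2q^{-1/2})\le2\varepsilon\tau\,e^{2\sqrt w}\;,
\end{equation*}
because the $i$-th prime is at least $i$. On the set in question $S=-2\varepsilon\tau$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
By Lemma~\ref{equiv} it suffices to compute $F_N$ for a given $N<p$. In Lemma~\ref{cover} take the largest $w$ for which $Q\tau^3\le p^{1/2}$, and take $\varepsilon=2^{-\lfloor w/2\rfloor}$. Since $\log Q\sim w\log w$, we have
\begin{equation}\label{tau}
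\log\tau=\Big(\frac{\log2}{2}+o(1)\Big)\frac{\log p}{\log\log p}\;.
\end{equation}
In particular $e^{2\sqrt w}$ and all fixed powers of $\log p$ are $\tau^{o(1)}$.

For $m\mid Q$ and $0\le a\le m$ consider the arc
\begin{equation*}
A_{m,a}=\Big[\frac{a-\varepsilon}{m},\frac{a+\varepsilon}{m}\Big]\;.
\end{equation*}
There are at most $2Q\tau$ arcs, and those with the same $m$ are disjoint. Let $I_{m,a}$ be the set of integers $k\in[1,N]$ such that $k/p$ lies in $A_{m,a}$ and in no arc with smaller $m$. An arc with smaller $m$ is longer than $A_{m,a}$, so it can only remove an initial or a final segment from $A_{m,a}$. Thus $I_{m,a}$ is an interval, possibly empty.

The integers of $[1,N]$ which lie in no $I_{m,a}$ form $O(Q\tau)$ intervals, which we call the gaps. By Lemma~\ref{cover} the gaps contain at most $p\,\tau^{-1/2+o(1)}+O(Q\tau)$ integers. The partition into the $I_{m,a}$ and the gaps is found in time $\Ot(Q\tau^2)$, by merging sorted lists of endpoints for one $m$ at a time.

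Apply Lemma~\ref{distribution} to $I_{m,a}$ with $d=Q/m$, and leave the gaps as they are. This expresses $F_N$ through products over
\begin{equation*}
T\le\sum_{m\mid Q}(m+1)\frac Qm+O(Q\tau)=O(Q\tau)
\end{equation*}
intervals. Suppose that $y$ lies in one of the intervals coming from $I_{m,a}$. Then $(Q/m)y\equiv k\pmod p$ for some $k\in I_{m,a}$, and hence
\begin{equation*}
\|Qy/p\|=\|mk/p\|\le\varepsilon\;.
\end{equation*}
This condition on $y$ involves neither $m$ nor $a$. As $Q$ is prime to $p$, it holds for at most $2\varepsilon p$ integers $y\in[1,p-1]$. The union of all $T$ intervals therefore has at most $p\,\tau^{-1/2+o(1)}$ elements.

By Proposition~\ref{many} the $T$ products cost $p^{1/2}\tau^{-1/4+o(1)}+\Ot(Q\tau)$, and combining them costs $\Ot(Q\tau)$. Since $Q\tau^2\le p^{1/2}/\tau$, the total is $p^{1/2}\tau^{-1/4+o(1)}$. By \eqref{tau} this is the required bound.
\end{proof}

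The next deduction applies equally to part (b), which is proved in the next section.

\begin{proof}[Proof of Corollary~\ref{polylog}]
We represent $\alpha$ by the variable modulo the $d$-th cyclotomic polynomial. Use the theorem and Lemma~\ref{equiv} with $r+n$ in place of $r$. This gives any $F_N$, hence $N!$, and also any $P(I;X)$ as a quotient. Lemma~\ref{distribution} gives the product of $k+X$ over the $k\le N$ in a given class modulo $d$. The coefficient of $X^{n-1}$ in its logarithmic derivative is $(-1)^{n-1}\sum k^{-n}$, summed over these $k$, and it is known modulo $p^r$. This gives $\sum_{k\le N}\alpha^k/k^n$.

Now let $d>1$ and put $\Lip_n(z)=\Li_n(z)-p^{-n}\Li_n(z^p)$. We use two formulas from the proofs of Proposition 2.1 and Corollary 2.2 in \cite{Bes}. The first, due to Coleman, is $\Lip_n(\alpha)=\int_{\Z_p^\times}x^{-n}d\mu_\alpha(x)$, where $\mu_z(a+p^m\Z_p)=z^a/(1-z^{p^m})$ for $0\le a<p^m$. The $j$-th moment of $\mu_z$ is the rational function $M_j(z)=(z\,d/dz)^j(1-z)^{-1}$. Substituting $x=k+pu$ we find
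\begin{equation*}
\Lip_n(\alpha)\equiv\sum_{j=0}^{r-1}\binom{-n}{j}p^jM_j(\alpha^p)\sum_{k=1}^{p-1}\frac{\alpha^k}{k^{n+j}}\pmod{p^r}\;,
\end{equation*}
and we have just seen how to compute the inner sums. The second formula, in which $e$ is the order of $p$ modulo $d$, is
\begin{equation*}
\Li_n(\alpha)=\frac{p^n}{p^{en}-1}\sum_{i=0}^{e-1}p^{(e-1-i)n}\Lip_n(\alpha^{p^i})\;.
\end{equation*}
It has at most $d$ terms, and the result follows.
\end{proof}

\begin{remark}\label{weightone}
In weight one, $\sum_{k\le N}z^k/k$ can be computed deterministically in time $\Ot(p^{1/3})$ for every $p$, every $z\in\F_p$ and every $N<p$. The argument is in the spirit of E.~Lehmer's congruences~\cite{Leh}. Let $d=\lceil p^{1/3}\rceil$ and lift $z$ to an integer. Since
\begin{equation*}
\fli_1(Y)\equiv\frac{1-Y^p-(1-Y)^p}{p}\pmod p\;,
\end{equation*}
repeated squaring in $(\Z/p^2)[Y]/(Y^d-z)$ gives the remainder $\sum_{c<d}b_cY^c$ of $\fli_1(Y)$ modulo $(p,Y^d-z)$ in time $\Ot(d)$. The substitution of Lemma~\ref{distribution} shows that
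\begin{equation*}
\sum_{jp/d<k<(j+1)p/d}\frac{z^k}{k}\equiv d\,z^{\lceil jp/d\rceil}b_c\pmod p\;,\qquad c\equiv-jp\pmod d\;.
\end{equation*}
There remains a sum over an interval of length at most $p^{2/3}$. It is obtained, apart from fewer than $d$ terms, by evaluating the numerator and denominator of $\sum_{i=1}^dz^i/(Y+i)$ at no more than $d$ points.
\end{remark}

\section{Another method, with a power saving}
\label{sec:another}

The saving in the last section is limited by the number of divisors of $Q$, which is $p^{o(1)}$. To prove part (b) we use Frobenius in place of the distribution relation. A Gauss sum over $\F_{p^f}$ is, up to a known factor, a product of $f$ values of $\Gamma_p$. If the character has small order, the sum can be found quickly. We shall see that these sums give enough products to reach any value of the $p$-adic beta function through short intervals.

Fix an odd prime $f$. Let $\ell<p$ be a prime modulo which $p$ has order $f$, so that $\ell$ is odd and divides $1+p+\dots+p^{f-1}$. Let $\zeta$ be a primitive $\ell$-th root of unity, and write $\langle t\rangle$ for the fractional part of $t$. Implied constants may depend on $r$ and $f$.

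We use the following case of the theorem of Lenstra and Silverberg~\cite{LS}. \emph{There is a deterministic algorithm which, given a nonzero ideal $\mathfrak a$ of $\Z[\zeta]$ and an element $b$, decides whether $\mathfrak a$ has a generator $g$ with $g\bar g=b$, and finds one if so. Its running time is polynomial in $\ell$ and the length of the input.}

\begin{lemma}\label{gauss}
There is an absolute constant $C\ge1$ such that, for $a$ prime to $\ell$, the product $\prod_{i=0}^{f-1}\Gamma_p(\langle ap^i/\ell\rangle)$ can be computed modulo $p^r$ in expected time $O((\ell\log p)^C)$.
\end{lemma}
\begin{proof}
Factor the $\ell$-th cyclotomic polynomial modulo $p$. This takes expected polynomial time \cite[Chapter 14]{GG}, and it is our only use of random bits. One factor defines a prime $\mathfrak p$ of $\Z[\zeta]$ with residue field $\F_q$, $q=p^f$, and an embedding of $\Z[\zeta]$ in the Witt vectors of $\F_q$. Let $\omega$ be the Teichm\"uller character of $\F_q^\times$ and $\psi$ a nontrivial additive character of $\F_p$, and put
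\begin{equation*}
g_a=-\sum_{x\in\F_q^\times}\omega(x)^{-a(q-1)/\ell}\,\psi(\operatorname{Tr}x)\;,\qquad s(a)=\sum_{i=0}^{f-1}\langle ap^i/\ell\rangle\in\Z\;.
\end{equation*}
The multiplicative character here is trivial on $\F_p^\times$, since $\ell\nmid p-1$. So $g_a$ does not depend on $\psi$, and it lies in $\Z[\zeta]$. The Gross--Koblitz formula~\cite{GK} states that
\begin{equation}\label{GK}
g_a=(-p)^{s(a)}\prod_{i=0}^{f-1}\Gamma_p(\langle ap^i/\ell\rangle)\;.
\end{equation}

Let $\sigma_c$ be the automorphism $\zeta\mapsto\zeta^c$. We have $g_a\bar g_a=q$ and $\sigma_c(g_a)=g_{ca}$. Thus $g_a$ is a unit away from $p$, and by \eqref{GK} it has valuation $s(ca)\le f$ at $\sigma_c^{-1}\mathfrak p$. We can therefore compute the ideal $(g_a)$ in polynomial time. The theorem quoted above gives a generator $g$ with $g\bar g=q$. All conjugates of the unit $g/g_a$ have absolute value $1$, so $g_a$ is one of the $2\ell$ numbers $\pm\zeta^jg$.

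To identify it, note that $\sigma_p(g_a)=g_a$ and $g_a\equiv1\pmod{1-\zeta}$. The first condition determines $j$, because $p\not\equiv1\pmod\ell$, and the second determines the sign. Finally we compute the embedding modulo $p^{r+f}$ by Hensel's lemma and apply \eqref{GK}.
\end{proof}

\begin{proposition}\label{beta}
Given $\ell$, any value of $\Gamma_p$ modulo $p^r$ can be computed in expected time
\begin{equation}\label{cost}
\Ot\big(\ell^C+p^{1/2}\ell^{-1/(2f-2)}\big)\;.
\end{equation}
\end{proposition}
\begin{proof}
For bounded $\ell$ this follows from part (a), so let $\ell$ be large and put $\eta=\ell^{-1/(f-1)}$. We first show how to compute $\prod_{i=0}^{f-1}\Gamma_p(1+u_i)$ in time \eqref{cost}, when the $u_i$ are integers of $O(\log p)$ digits with sum $-1$.

Write $u_i=N_i-pt_i$ with $0\le N_i<p$. Then $s=\sum t_i$ satisfies $\sum N_i=sp-1$, so $1\le s\le f-1$. Define
\begin{equation*}
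\Phi(\theta)=\prod_{i=0}^{f-1}\Gamma_p(1+N_i-p\theta_i)\;,\qquad\theta\in\Z_p^f\;.
\end{equation*}
By Lemma~\ref{equiv}, $\Phi$ is given modulo $p^r$ by a polynomial over $\Z_p$ of total degree less than $2r$. We want its value at the point $t=(t_i)$ of the hyperplane $\sum\theta_i=s$. We shall get it by interpolation on this hyperplane.

Let $\Lambda=\Z^f+\Z\cdot(1,p,\dots,p^{f-1})/\ell$. A point $\theta\in\Lambda$ in the open cube $(0,1)^f$ has coordinates $\theta_i=\langle ap^i/\ell\rangle$ with $a$ prime to $\ell$. With indices taken modulo $f$ we have
\begin{equation*}
1+\lfloor p\theta_i\rfloor-p\theta_i=1-\theta_{i+1}=\langle-ap^{i+1}/\ell\rangle\;.
\end{equation*}
So Lemma~\ref{gauss} computes $\prod_i\Gamma_p(1+\lfloor p\theta_i\rfloor-p\theta_i)$. By \eqref{shift}, this differs from $\Phi(\theta)$ by a known sign and $f$ factors $P(J_i;-p\theta_i)^{\pm1}$, where $J_i$ is the interval between $\lfloor p\theta_i\rfloor$ and $N_i$. By Proposition~\ref{many} we can therefore compute $\Phi(\theta)$ in time \eqref{cost}, provided that
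\begin{equation}\label{near}
\theta\in\Lambda\cap(0,1)^f\quad\text{and}\quad\theta_i=N_i/p+O(\eta)\text{ for all }i\;.
\end{equation}

Next we find a grid of such points. Let $\Lambda_0\subset\Lambda$ and $A\subset\Z^f$ be the sublattices on which the sum of the coordinates is zero. They have rank $f-1$, and $[\Lambda_0:A]=\ell$. By Minkowski's theorem $\Lambda_0$ contains a nonzero vector $v$ of length $O(\eta)$. We find one by examining the shortest representatives of the $\ell$ classes of $\Lambda/\Z^f$.

The cyclic shift of coordinates preserves $\Lambda_0$, since $p^f\equiv1\pmod\ell$. It makes $A\otimes\Q$ a one dimensional vector space over $\Q[Y]/(1+Y+\dots+Y^{f-1})$, which is a field because $f$ is prime. Hence $f-1$ consecutive shifts $v_1,\dots,v_{f-1}$ of $v$ are linearly independent. They all have length $O(\eta)$, so by Hadamard's inequality they span a sublattice of index $O(1)$ in $\Lambda_0$. As $p$ is large and $p\ne\ell$, they form a $\Z_p$-basis of $A\otimes\Z_p$.

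For a constant $\kappa$, consider the point $\xi$ with coordinates
\begin{equation*}
\xi_i=(1-\kappa\eta)\Big(\frac{N_i}{p}+\frac1{fp}\Big)+\kappa\eta\,\frac sf\;.
\end{equation*}
These have sum $s$ and lie in $[\kappa\eta/f,1-\kappa\eta/f]$. Rounding in the basis $(v_j)$ gives a point $\theta^0\in(s,0,\dots,0)+\sum\Z v_j$ at distance $O(\eta)$ from $\xi$, with an implied constant independent of $\kappa$. If $\kappa$ is large enough in terms of $r$ and $f$, then all the points
\begin{equation*}
\theta^0+e_1v_1+\dots+e_{f-1}v_{f-1}\;,\qquad e_j\in\{0,\dots,2r-1\}\;,
\end{equation*}
satisfy \eqref{near}. We compute $\Phi$ at these $O(1)$ points. Since $p>2r$, Lagrange interpolation gives $\Phi(\theta^0+\sum e_jv_j)$ modulo $p^r$ for all $e_j\in\Z_p$. This includes $\Phi(t)$, because $t-\theta^0\in A\otimes\Z_p$.

Now take $(u_i)=(u,u',-1-u-u',0,\dots,0)$. We have $\Gamma_p(1)=-1$, and $\Gamma_p(x)\Gamma_p(1-x)=(-1)^{x_0}$, where $x_0\in[1,p]$ is congruent to $x$ modulo $p$. So we have computed
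\begin{equation*}
\frac{\Gamma_p(1+u)\,\Gamma_p(1+u')}{\Gamma_p(1+u+u')}\pmod{p^r}\;.
\end{equation*}
Starting from $\Gamma_p(2)=1$, we reach $\Gamma_p(1+u)$ for any $1\le u\le p^r$ in $O(\log p)$ steps, each of which doubles $u$ or adds $1$ to it.
\end{proof}

It remains to see that a suitable $\ell$ usually exists. Each choice of $f$ gives a new chance, and this makes the exceptional set small.

\begin{lemma}\label{sieve}
Let $f_1<\dots<f_k$ be the first $k$ odd primes and let $0<\beta\le1/(5k+5)$. Call $p$ good if there is a prime $\ell\in(p^{\beta/2},p^{2\beta}]$ modulo which the order of $p$ is one of the $f_j$. The primes which are not good have upper density at most $4/(2^k\beta)$.
\end{lemma}
\begin{proof}
Let $x\to\infty$ and put $z=x^\beta$. For every prime $\ell\le z$ we sift out the class $0$ modulo $\ell$. For $\ell\in(z^{1/2},z]$ we also sift out the classes whose order is one of the $f_j$. The number of classes removed is $\rho(\ell)=1$ for $\ell\le z^{1/2}$, and $\rho(\ell)=1+\sum_{f_j\mid\ell-1}(f_j-1)$ for $z^{1/2}<\ell\le z$. A prime $p\in(x^{1/2},x]$ which is not good survives. By the large sieve~\cite{MV}, at most $2x/L$ positive integers up to $x$ survive, where
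\begin{equation*}
L=\sum_{d\le x^{1/2}}\ \prod_{\ell\mid d}\frac{\rho(\ell)}{\ell-\rho(\ell)}
\end{equation*}
and $d$ runs over squarefree products of primes $\ell\le z$.

Form a random $d$ by including each $\ell\le z$ independently with probability $\rho(\ell)/\ell$. Then $L\prod_{\ell\le z}(1-\rho(\ell)/\ell)$ is the probability that $d\le x^{1/2}$. By Mertens' theorem for arithmetic progressions, the mean of $\log d$ is $(1+k/2+o(1))\log z$, which is at most $\frac15\log x$. By Markov's inequality the probability is at least $1/2$. Mertens' theorem also gives $\sum_{\ell\le z}(\rho(\ell)-1)/\ell=k\log2+o(1)$. Therefore
\begin{equation*}
L\ge\frac12\prod_{\ell\le z}\Big(1-\frac1\ell\Big)^{-1}\exp\Big(\sum_{\ell\le z}\frac{\rho(\ell)-1}{\ell}\Big)\ge\Big(\frac12+o(1)\Big)2^k\beta\log x\;,
\end{equation*}
and the prime number theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
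By enlarging $C_0$ we may assume that $\delta$ is smaller than a suitable absolute constant. Put $k=\lfloor\delta^{-2/5}\rfloor$ and $\beta=1/(5C(k+1))$. By Lemma~\ref{sieve} the primes which are not good have upper density at most
\begin{equation*}
20C(k+1)2^{-k}\le\exp(-\delta^{-1/3})\;.
\end{equation*}
If $p$ is good, we find $\ell$ and $f$ by trial, in time $\Ot(p^{3\beta})$. Both $p^{3\beta}$ and $\ell^C$ are at most $p^{3/10}$. Proposition~\ref{beta} then gives a total expected time of
\begin{equation*}
\Ot\big(p^{3/10}+p^{1/2-\beta/(4f_k)}\big)\;.
\end{equation*}
Since $f_k=O(k\log k)$, the number $\beta/(4f_k)$ is at least an absolute constant times $\delta^{4/5}/\log(1/\delta)$. This exceeds $2\delta$ for small $\delta$, so the time is $O(p^{1/2-\delta})$.
\end{proof}

\begin{thebibliography}{BHMT}

\bibitem[Bes]{Bes} A.~Besser, \emph{Finite and $p$-adic polylogarithms}, Compositio Math. \textbf{130} (2002), 215--223.

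\bibitem[BdJ]{BdJ} A.~Besser and R.~de Jeu, \emph{$\Lip$-service? An algorithm for computing $p$-adic polylogarithms}, Math. Comp. \textbf{77} (2008), 1105--1134.

\bibitem[BHMT]{BHMT} A.~R. Booker, S.~Hathi, M.~J. Mossinghoff and T.~S. Trudgian, \emph{Wolstenholme and Vandiver primes}, Ramanujan J. \textbf{58} (2022), 913--941.

\bibitem[BGS]{BGS} A.~Bostan, P.~Gaudry and \'E.~Schost, \emph{Linear recurrences with polynomial coefficients and application to integer factorization and Cartier--Manin operator}, SIAM J. Comput. \textbf{36} (2007), 1777--1806.

\bibitem[CC]{CC} D.~V. Chudnovsky and G.~V. Chudnovsky, \emph{Approximations and complex multiplication according to Ramanujan}, in: Ramanujan revisited, Academic Press, 1988, 375--472.

\bibitem[Col]{Col} R.~Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. \textbf{69} (1982), 171--208.

\bibitem[CGH]{CGH} E.~Costa, R.~Gerbicz and D.~Harvey, \emph{A search for Wilson primes}, Math. Comp. \textbf{83} (2014), 3071--3091.

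\bibitem[CDP]{CDP} R.~Crandall, K.~Dilcher and C.~Pomerance, \emph{A search for Wieferich and Wilson primes}, Math. Comp. \textbf{66} (1997), 433--449.

\bibitem[EG]{EG} P.~Elbaz-Vincent and H.~Gangl, \emph{On poly(ana)logs I}, with an appendix by M.~Kontsevich, Compositio Math. \textbf{130} (2002), 161--214.

\bibitem[GG]{GG} J.~von zur Gathen and J.~Gerhard, \emph{Modern computer algebra}, third edition, Cambridge University Press, 2013.

\bibitem[GS]{GS} C.~Gentry and M.~Szydlo, \emph{Cryptanalysis of the revised NTRU signature scheme}, in: EUROCRYPT 2002, Lecture Notes in Comput. Sci. 2332, 299--320.

\bibitem[GK]{GK} B.~H. Gross and N.~Koblitz, \emph{Gauss sums and the $p$-adic $\Gamma$-function}, Ann. of Math. \textbf{109} (1979), 569--581.

\bibitem[Leh]{Leh} E.~Lehmer, \emph{On congruences involving Bernoulli numbers and the quotients of Fermat and Wilson}, Ann. of Math. \textbf{39} (1938), 350--360.

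\bibitem[LS]{LS} H.~W. Lenstra, Jr. and A.~Silverberg, \emph{Testing isomorphism of lattices over CM-orders}, SIAM J. Comput. \textbf{48} (2019), 1300--1334.

\bibitem[MV]{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{The large sieve}, Mathematika \textbf{20} (1973), 119--134.

\bibitem[Str]{Str} V.~Strassen, \emph{Einige Resultate \"uber Berechnungskomplexit\"at}, Jber. Deutsch. Math.-Verein. \textbf{78} (1976/77), 1--8.

\bibitem[Tal]{Tal} Y.~Tal, \emph{Quantum algorithms for modular factorials}, preprint, 2026.

\bibitem[TW]{TW} J.~W. Tanner and S.~S. Wagstaff, Jr., \emph{New congruences for the Bernoulli numbers}, Math. Comp. \textbf{48} (1987), 341--350.

\end{thebibliography}
\end{document}
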